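# STABLE RANK AND THE MAXIMAL IDEAL SPACE OF $H^\infty$ OUTSIDE A CANTOR SET

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Omega$ be the complement of a uniformly disconnected compact set whose dimension is uniformly greater than one, such as the square of the middle-thirds Cantor set. We prove that $H^\infty(\Omega)$ has Bass stable rank one, that its finitely generated projective modules are free, and that its matrix completion problem is always solvable. These results follow from a description of the maximal ideal space, which has dimension two and trivial second cohomology.

## 1. Introduction.

For a domain $\Omega$ in the Riemann sphere, let $H^\infty(\Omega)$ be the Banach algebra of bounded holomorphic functions on $\Omega$, and let $\mathcal M$ be its maximal ideal space. We regard $\Omega$ as a subset of $\mathcal M$, and elements of $H^\infty(\Omega)$ as functions on $\mathcal M$.

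For the unit disk, Carleson [C] proved that $\Omega$ is dense in $\mathcal M$, Treil [Tr] that the algebra has stable rank one, and Suárez [S] that $\dim\mathcal M=2$. Brudnyi [Br1] deduced a matrix completion theorem from the last result, by a topological argument designed to extend to other planar domains. Theorems of this kind are now known for finitely connected domains [To], for certain infinitely connected domains of Behrens type [Br2], and for coverings of finite bordered Riemann surfaces [Br3]. In each case the theory is transferred from the disk.

We treat complements of Cantor sets, for which no such transfer is known. Let $E\subset\mathbb C$ be compact, of diameter $1$, and put $d(z)=\operatorname{dist}(z,E)$. Assume that for some $C_0\ge1$ and $0<\beta<1$:

**(D)** for every $r>0$, each component of $\{d<r\}$ has diameter at most $C_0r$;

**(T)** for $x\in E$ and $0<r\le1$, there is a probability measure $\lambda$ on $E\cap D(x,r)$ with $\lambda(D(y,t))\le C_0(t/r)^{1+\beta}$ for all discs $D(y,t)$.

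Throughout the paper $\Omega=\widehat{\mathbb C}\setminus E$ and $H^\infty=H^\infty(\Omega)$.

**Theorem 1.1.**

(a) *$H^\infty$ has Bass stable rank one. More precisely, if $f,g\in H^\infty$ and $\inf_\Omega(|f|+|g|)>0$, then $f+cg$ is invertible for some $c\in H^\infty$.*

(b) *Every finitely generated projective $H^\infty$-module is free.*

(c) *Let $A$ be $H^\infty$, or any commutative unital Banach algebra admitting a morphism $H^\infty\to A$ with dense image. A $k\times n$ matrix over $A$, $k<n$, whose minors of order $k$ lie in no common maximal ideal can be completed to an $n\times n$ matrix of determinant one.*

**Examples.** (1) Let $E$ be a rescaled copy of $K\times K$, where $K$ is the middle-thirds Cantor set. More generally, take a four-corner Cantor set whose ratios stay in a compact subinterval of $(1/4,1/2)$. Jones observed that the values of Green's function at its critical points are then not summable (see [Ha]). The projection method of [JM] therefore does not apply.

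(2) Conditions (D) and (T) hold for strongly separated self-similar sets and for limit sets of Schottky groups, whenever the dimension exceeds one. In the second case $\Omega$ is a regular covering of a compact Riemann surface.

Theorem 1.1 is a consequence of the following topological result.

**Theorem 1.2.**

(a) *$\Omega$ is dense in $\mathcal M$, and $\dim\mathcal M=2$.*

(b) *Let $Z\subset\mathcal M$ be the zero set of some $g\in H^\infty$, and let $\xi$ be a complex line bundle on $\mathcal M$. Every nowhere vanishing section of $\xi$ over $Z$ extends to a nowhere vanishing section over $\mathcal M$. In particular, $\check H^2(\mathcal M,\mathbb Z)=0$.*

For $K\times K$, the density assertion alone is Problem 9.17 of [HL]. The closest published results on density are those of Garnett and Jones [GJ] for subsets of the line, and of Handy [Ha] for square Cantor sets with gap ratios $o(1/\log\log n)$. Here density is an intermediate step. The other assertions require, in addition, substitutes for Carleson contours and interpolating Blaschke products.

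Several ideas come from earlier work. Approximation by functions with Carleson gradient goes back to Carleson, Varopoulos and Garnett (see [G], Ch. VIII). Theorem 2.2 below is modelled on Bishop's theorem for the disk [Bi], and the paths of Section 8 play the part of Treil's slits. Cauchy transforms of pieces of $E$ are used for localization, as in Vitushkin's method and in [Ha]. The use of martingale convexity is in the spirit of Janson [J].

## 2. Carleson Families.

**2.1.** Put $\rho=1/(100C_0)$. The *nodes* of generation $j\ge1$ are the components of $\{d<\rho^j\}$. The sphere is the *root*, of generation $0$. Under inclusion the nodes form a tree.

For a node $Q$ of generation $j$, write $r_Q=\rho^j$. Let $Q^{(i)}$ be its $i$-th ancestor, and let $\mathcal D_k(Q)$ be the set of its descendants $k$ generations down. By (D), there is $b$ such that at most $b^l$ nodes lie at tree distance $l$ from a given node. A *chain* is a sequence of nodes, each a child of the preceding one. A *ray* is an infinite chain. Set
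$$S_Q=\{z\in Q:d(z)\ge\rho r_Q\},\qquad S_Q^+=\{z\in Q:d(z)\ge\rho^2r_Q\}.$$
The *shells* $S_Q$ partition $\Omega$.

We shall use the following joining property.

**(J)** If $d(z),d(w)\ge cr$ and $|z-w|\le Cr$, then $z$ and $w$ can be joined by a path in $D(z,C'r)\cap\{d>c'r\}$, where $c',C'$ depend only on $c,C,C_0$.

Indeed, by (D), no component of the compact set $\{d\le c'r\}\cup\partial D(z,C'r)$ separates $z$ from $w$ when $c'$ is small and $C'$ is large. Hence the set itself does not separate them. In particular, $\Omega$ is connected.

**2.2.** Let $n\ge3$, and put
$$\Gamma=\{d=\rho^{n+2}\},\qquad L=\{d\ge\rho^{n+2}\}\cup\{\infty\}.$$
A *test measure* is a complex measure $\nu$ on $\Gamma$ that annihilates all functions holomorphic near $L$. Put
$$h(z)=\int\frac{d\nu(\zeta)}{\zeta-z},\qquad m_Q(F)=r_Q\sup_{S_Q}|F|,\qquad m_Q=m_Q(h).$$
Whenever a test measure is present, only nodes of generation at most $n$ are considered. Constants, including those implied by $\lesssim$, never depend on $n$ or $\nu$.

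A family $\mathcal C$ of nodes is *Carleson* if $\sum_{Q\in\mathcal C}m_Q\lesssim\|\nu\|$ for all test measures. For $f\in H^\infty$, put $\alpha_Q=\alpha_Q(f)=\operatorname{diam}f(S_Q^+)$.

**Theorem 2.1.** *There is $J$, depending only on $E$, such that for $\|f\|\le1$,*
$$\sum_Q\alpha_Q^J\,m_Q\lesssim\|\nu\|.$$

Let $\mathcal U$ consist of the bounded, locally Lipschitz functions $u$ on $\Omega$ with the following properties: $u$ is constant near $\infty$, $|\nabla u|\lesssim1/d$, and $\nabla u=0$ outside the shells of some Carleson family. This is a self-adjoint algebra.

**Theorem 2.2.** *$\Omega$ is dense in $\mathcal M$, and $C(\mathcal M)|_\Omega$ is the uniform closure of $\mathcal U$. A family $\mathcal C$ is Carleson if and only if $\inf_{Q\in\mathcal C}\alpha_Q(f)>0$ for some $f\in H^\infty$.*

## 3. Proof of Theorem 1.1.

We assume Theorem 1.2.

**(a)** By density, $f$ has no zero on the zero set $Z$ of $g$. By Theorem 1.2(b), $f|_Z$ extends to a nowhere vanishing continuous function on $\mathcal M$. In any commutative unital Banach algebra, the existence of such an extension implies that $f+cg$ is invertible for some $c$; this is the theorem of Corach and Suárez [CS].

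**(b)** On a compact space of dimension at most two, a complex vector bundle of constant positive rank is the sum of a trivial bundle and a line bundle ([Br1], Lemma 3.2). Since $\mathcal M$ is connected, Theorem 1.2 shows that all vector bundles on $\mathcal M$ are trivial. By the Novodvorskii–Taylor theorem [Ta], isomorphism classes of these bundles correspond bijectively to those of finitely generated projective modules.

**(c)** The maximal ideal space of $A$ is homeomorphic to a closed subset of $\mathcal M$, so it has dimension at most two. Under this condition the completion exists by [Br1], Section 3, which rests on Lin's theorem [L]. $\Box$

## 4. Properties of Test Measures.

Let $G$ be holomorphic near $L$. Since $\nu$ annihilates $(G(\zeta)-G(z))/(\zeta-z)$,
$$G(z)h(z)=\int\frac{G\,d\nu}{\zeta-z}\qquad(d(z)>\rho^{n+2}).\tag{4.1}$$
Moreover, $h=0$ off $L$, and $\Gamma$ has area zero. The Cauchy–Pompeiu formula therefore gives
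$$\int\psi\,d\nu=\frac1\pi\int_L\bar\partial\psi\cdot h\,dA\tag{4.2}$$
for $\psi$ Lipschitz near $L$ and holomorphic near $\infty$.

Let $\chi_Q=\min(1,2-2d/r_Q)$ on $Q$ and $\chi_Q=0$ elsewhere; for the root, let $\chi_Q=1$. Write $\nu_G(Q)=\int_QG\,d\nu$. Taking $\psi=\chi_QG$ in (4.2), we get
$$|\nu_G(Q)|\lesssim m_Q(Gh).\tag{4.3}$$

For $0<d(z)<1$, let $\lambda$ be the measure from (T) for the disc of radius $d(z)/4$ about a point of $E$ nearest to $z$. Put
$$\gamma_z(w)=d(z)\int\frac{d\lambda(y)}{y-w}.$$
Then $|\gamma_z(z)|\ge3/4$ and $|\gamma_z(w)|\le d(z)/d(w)$. The growth bound in (T) gives the standard estimates
$$|\gamma_z(w)|\lesssim\frac{d(z)}{d(z)+|w-z|},\qquad|\gamma_z(w)-\gamma_z(w')|\lesssim\Big(\frac{|w-w'|}{d(z)}\Big)^\beta.$$
By (4.1) with $G=\gamma_z^2$, we have $m_Q\lesssim\int(1+\operatorname{dist}(\zeta,Q)/r_Q)^{-3}d|\nu|$. Hence, for each $j\le n$,
$$\sum_{Q\text{ of generation }j}m_Q\lesssim\|\nu\|.\tag{4.4}$$

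**Lemma 4.1.** *Let $Q$ be a child of a node $P$ of generation $j$, and let $x\in E\cap P$. For $G$ holomorphic near $L$ and every integer $N\ge1$,*
$$m_Q(Gh)\le C^NI_P(G)+2^{-N}m_P(Gh),$$
*where*
$$I_P(G)=\sum_k\rho^{\beta k}\sum_{R\in\mathcal D_k(P),\ x\notin R}|\nu_G(R)|+\rho^{\beta(n-j)}\int_P|G|\,d|\nu|.$$

**Proof.** Fix $z\in S_Q$ and put
$$K(\zeta)=r_Q\Big(\frac{\gamma_z(\zeta)}{\gamma_z(z)}\Big)^N\frac{\zeta-x}{(z-x)(\zeta-z)}.$$
By (4.1),
$$r_QG(z)h(z)=\int_PKG\,d\nu+\int(1-\chi_P)KG\,d\nu.$$
On the support of $\nabla\chi_P$ we have $|\gamma_z/\gamma_z(z)|\le3\rho$. By (4.2), the second integral is $\lesssim(3\rho)^Nm_P(Gh)$.

On $P\cap(E\cup\Gamma)$ we have $|K(\zeta)-K(\zeta')|\le C^N(|\zeta-\zeta'|/r_P)^\beta$. Choose $x_R\in E\cap R$ for each node $R$, taking $x_R=x$ whenever $x\in R$. Since $K(x)=0$, for $\zeta\in\Gamma\cap P$ we can write
$$K(\zeta)=\sum_{\zeta\in R\subsetneq P}\big(K(x_R)-K(x_{R^{(1)}})\big)+O(C^N\rho^{\beta(n-j)}).$$
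The term for $R\in\mathcal D_k(P)$ is $O(C^N\rho^{\beta k})$, and it vanishes if $x\in R$. Integrate against $G\,d\nu$, and increase $N$ by a fixed amount to absorb the constant in the second integral. $\Box$

For $P$ of generation $j$ and $k\le n-j$, define the *defects*
$$\delta_k(P)=\sum_{R\in\mathcal D_k(P)}|\nu(R)|-|\nu(P)|,\qquad\Delta_P=\sum_k\rho^{\beta k}\delta_k(P)+\rho^{\beta(n-j)}|\nu|(P).$$
The sum of $|\nu(R)|$ over a generation increases with the generation and is at most $\|\nu\|$. Thus $\sum_P\delta_k(P)\le k\|\nu\|$, and
$$\sum_P\Delta_P\lesssim\|\nu\|.\tag{4.5}$$
For a family $\mathcal A$ of disjoint nodes inside $T$, telescoping gives
$$\sum_{R\in\mathcal A}|\nu(R)|\le|\nu(T)|+\sum_P\delta_1(P),\tag{4.6}$$
where $P$ runs over the nodes in $T$ that strictly contain a member of $\mathcal A$. Also $\sum_{R\in\mathcal D_k(P)}\Delta_R\le\rho^{-\beta k}\Delta_P$.

**Lemma 4.2.**

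(a) *For every $\Lambda>1$ and every child $Q$ of $P$, $\ m_Q\le C_\Lambda(|\nu(P)|+\Delta_P)+m_P/\Lambda$.*

(b) *$\sum_{R\in\mathcal D_k(P)}m_R\lesssim m_P+\rho^{-\beta k}\Delta_P$.*

(c) *For every chain $Q_0\supset Q_1\supset\cdots$, $\ \sum_im_{Q_i}\lesssim m_{Q_0}+\sum_i\Delta_{Q_i}$.*

**Proof.** Part (a) is Lemma 4.1 with $G=1$. Part (b) follows from (a), with $\Lambda=2b$, by induction on $k$.

For (c), take $x\in E$ in the last node of the chain. Let $\mathcal A$ consist of the children of nodes of the chain that are not themselves in the chain. A descendant of $Q_i$ that misses $x$ lies in a member of $\mathcal A$. Summing geometric series and using (4.6),
$$\sum_iI_{Q_i}(1)\lesssim\sum_{R\in\mathcal A}(|\nu(R)|+\Delta_R)+\sum_i\Delta_{Q_i}\lesssim m_{Q_0}+\sum_i\Delta_{Q_i}.$$
Now apply Lemma 4.1 with $N=1$. $\Box$

## 5. Proof of Theorem 2.1.

**5.1.** We may assume that $f$ is nonconstant. Put
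$$X_Q=\log(20/\alpha_Q)\ge2,\qquad q_Q=r_Q^3\sup_{S_Q}|(f')^2h|\lesssim m_Q.$$
The three circles theorem, applied along the paths in (J), gives $A=A(E)$ such that
$$X_{Q'}\le AX_Q,\qquad\max_{|w-z|\le d(z)/16}d(z)|f'(w)|\ge e^{-AX_Q}.\tag{5.1}$$
Here $Q'$ is adjacent to $Q$ in the first inequality. In the second, $z\in S_Q$ and $Q$ is not the root.

We use a standard estimate of Cartan type.

**Lemma 5.1.** *Let $\varphi$ be holomorphic in the unit disk, with $|\varphi|\le1$ and $\max_{|w|\le1/4}|\varphi|\ge e^{-Y}$, $Y\ge1$. Then on some circle $|w|=t\in[1/4,1/2]$ we have $|\varphi|\ge e^{-CY}$ and $|\varphi'/\varphi|\le CY^2$.*

**Proof.** There are at most $CY$ zeros $w_i$ in $|w|\le3/4$. Divide by their Blaschke product and apply Harnack's inequality to the quotient. Then choose $t$ with $|t-|w_i||\ge c/Y$ for all $i$ and $\sum_i\log(1/|t-|w_i||)\le CY$. $\Box$

Apply the lemma to $f'$, rescaled on $D(z,d(z)/2)$, and apply the maximum principle to $h$. For $P$ of generation between $1$ and $n-1$, this gives
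$$m_P\le e^{CX_P}\max_{\operatorname{dist}(R,P)\le3}q_R.\tag{5.2}$$

**5.2.** Let $s_1\ge s_2$ denote the singular values of a $2\times2$ matrix. Define norms
$$\|M\|_t=\max\{(1+t)s_1,\ s_1+s_2\},\qquad\Phi(M)=\int_0^2\|M\|_t\,d\omega(t),\qquad d\omega=\frac{dt}{t\log^2(4/t)}.$$
Put
$$M_R=\int_R\begin{pmatrix}1&f\\f&f^2\end{pmatrix}d\nu,\qquad\delta_k^*(P)=\sum_{R\in\mathcal D_k(P)}\Phi(M_R)-\Phi(M_P).$$
For $P$ of generation $j$, put
$$\Delta_P^*=\sum_k\rho^{\beta k}\delta_k^*(P)+\rho^{\beta(n-j)}|\nu|(P)+(\rho^{\beta j}+\rho^{\beta(n-j)})m_P.$$
The argument for (4.5), together with (4.4), gives $\sum_P\Delta_P^*\lesssim\|\nu\|$.

**Lemma 5.2.** *There are $C_1,J_0$, depending only on $E$, with the following property. Let $P$ have generation $j\ge1$, let $X\ge X_P$, put $k=\lceil C_1\log X\rceil$, and suppose $j+k+1\le n$. Then*
$$q_R\lesssim X^{J_0}(\Delta_P^*+e^{-X}m_P)\qquad(R\in\mathcal D_k(P)).$$

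**Proof.** By Takagi's factorization, there is a unitary $U$ with $UM_PU^t=\operatorname{diag}(s_1,s_2)$. Put $(p_1,p_2)^t=U(1,f)^t$ and $\tau=s_2/s_1$, with $\tau=0$ if $M_P=0$. For a node $R\subset P$, let $a_R,a_R',a_R''$ be the integrals of $p_1^2,\ p_1p_2,\ p_2^2$ over $R$ against $\nu$. These are the entries of $UM_RU^t$.

Define
$$\theta_t(R)=\begin{cases}\|M_R\|_t-(1+t)\operatorname{Re}a_R,&t\ge\tau,\\ \|M_R\|_t-\operatorname{Re}(a_R+a_R''),&t<\tau,\end{cases}\qquad\theta(R)=\int\theta_t(R)\,d\omega(t).$$
The largest singular value of $M_R$ is at least $(|a_R|^2+|a_R'|^2)^{1/2}$, and the sum of the two is at least $|a_R|+|a_R''|$. Hence $\theta_t(R)\ge0$. Since $\theta_t(P)=0$, we have $\sum_{R\in\mathcal D_l(P)}\theta(R)=\delta_l^*(P)$.

Suppose first that $\tau\ge e^{-X}$, and let $0<\varepsilon<1/2$. Each of the intervals $[\tau,(1+\varepsilon^2)\tau]$ and $[(1-\varepsilon^2)\tau,\tau)$ has $\omega$-measure $\gtrsim\varepsilon^2/X^2$. So each contains a point $t$ with
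$$\theta_t(R)\le\eta:=CX^2\varepsilon^{-2}\theta(R).$$
Dropping the index $R$ and writing $y=\tau|a|$, we obtain
$$(|a|^2+|a'|^2)^{1/2}\le\operatorname{Re}a+\eta,\qquad|a''|\le(1+\varepsilon^2)y+\eta,\qquad\operatorname{Re}a''\ge(1-\varepsilon^2)y-\eta.$$
Expanding $|a''-y|^2$ and $|a-|a||^2+|a'|^2$ gives
$$|a''-y|+|\tau a-y|+\sqrt\tau\,|a'|\lesssim\varepsilon y+\eta/\varepsilon.$$
Since $y\le\tau\operatorname{Re}a+\eta$, it follows that
$$\sqrt\tau\,|a_R'|+|a_R''-\tau a_R|\le C\varepsilon\tau\operatorname{Re}a_R+CX^2\varepsilon^{-3}\theta(R).\tag{5.3}$$

If instead $\tau<e^{-X}$, use a point of $[e^{-X},2e^{-X}]$ in the same way. This gives
$$|a_R''|\le2e^{-X}\operatorname{Re}a_R+CX^2\theta(R).\tag{5.4}$$
In this case we replace $\tau$ by $0$ for the rest of the proof.

Put $G_1=\sqrt\tau\,p_1p_2$ and $G_2=p_2^2-\tau p_1^2$. Pointwise,
$$|p_2|^2+\tau|p_1|^2\le2|G_1|+|G_2|.\tag{5.5}$$
For a chain $P=Q_0\supset\dots\supset Q_{k+1}$, put
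$$\mu_i=m_{Q_i}(G_1h)+m_{Q_i}(G_2h),\qquad\Theta=X^2\rho^{-\beta(k+1)}\Delta_P^*+e^{-X}m_P.$$
Sum (5.3) over $\mathcal D_l(Q_i)$, and note that $\tau|a_{Q_i}|\lesssim\mu_i$ by (4.3) and (5.5). In the second case, sum (5.4) over all of $\mathcal D_{i+l}(P)$ and use $|a_P|\lesssim m_P$. In both cases
$$I_{Q_i}(G_1)+I_{Q_i}(G_2)\lesssim\varepsilon\mu_i+\varepsilon^{-3}\Theta.$$
Lemma 4.1, with $\varepsilon$ exponentially small in $N$, now gives
$$\mu_{i+1}\le2^{1-N}\mu_i+C_2^N\Theta\qquad\text{for all }N\ge1.$$

Put $y_i=\max(1,\mu_i/\Theta)$, and choose the least $N\ge1$ with $(2C_2)^N\ge y_i$. Then $y_{i+1}\lesssim y_i^{\vartheta}$, where $\vartheta=\log C_2/\log(2C_2)<1$. Since $y_0\lesssim e^X$, for $C_1$ large we have $y_i\lesssim1$ when $i\ge k-1$. By (5.5),
$$m_R(p_2^2h)\lesssim\Theta\qquad\text{for }R\in\mathcal D_i(P),\ k-1\le i\le k+1.\tag{5.6}$$

Finally, write $p_2=c_0+c_1f$, where $|c_0|^2+|c_1|^2=1$. Let $R\in\mathcal D_k(P)$ and $z\in S_R$. If $|c_1|<1/4$, then $|p_2|\ge1/2$, and so $q_R\lesssim\Theta$.

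Otherwise, (5.1) allows us to apply Lemma 5.1 to $p_2/2$ on $D(z,d(z)/2)$, with $Y\lesssim X_R\le A^kX\lesssim X^C$. On the resulting circle, $d(z)|f'|\lesssim X^C|p_2|$. This circle lies in shells covered by (5.6). The maximum principle for $(f')^2h$ gives $q_R\lesssim X^C\Theta$. Since $\rho^{-\beta k}\lesssim X^C$, the lemma follows. $\Box$

**5.3.** Let $\Lambda$ be a large constant. Call $Q$ a *peak* if $q_R\le\Lambda^{\operatorname{dist}(Q,R)}q_Q$ for all $R$. We claim that every peak satisfies
$$q_Q\le C(\Lambda)X_Q^{J_1}(\Delta_Q^*+\Delta_{Q^{(1)}}^*),\tag{5.7}$$
with $J_1$ independent of $\Lambda$. For the root the last term is omitted.

Put $P=Q^{(1)}$ and $X=KX_P$, with $K=K(\Lambda)$ to be chosen, and let $k$ be as in Lemma 5.2. If $Q$ has generation at most $2$ or greater than $n-k$, then (5.7) follows from $q_Q\lesssim m_Q$ and the last term of $\Delta_Q^*$.

Otherwise, for $z\in S_Q$, apply the maximum principle to $\gamma_z^N(f')^2h$ on $P\cap\{d>\rho^{k+1}r_P\}$. We obtain
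$$q_Q\le C^N\rho^{-3k}\max_{R\in\mathcal D_k(P)}q_R+(2\rho)^Nq_P.$$
Since $q_P\le\Lambda q_Q$, the last term can be absorbed by taking $N=N(\Lambda)$. Lemma 5.2 and (5.2) then give
$$q_Q\le C(\Lambda)X^{J_1}\big(\Delta_P^*+e^{-X}e^{CX_P}\Lambda^4q_Q\big).$$
For $K$ large, the last term is again absorbed. This proves (5.7).

Given any node $R$, choose $Q$ maximizing $\Lambda^{-l}q_Q$, where $l=\operatorname{dist}(R,Q)$. Then $Q$ is a peak, $q_R\le\Lambda^{-l}q_Q$, and $X_Q\le A^lX_R$. Taking $\Lambda=2bA^{J_1}$ and summing, we get
$$\sum_Rq_RX_R^{-J_1}\lesssim\sum_Q\Delta_Q^*\lesssim\|\nu\|.$$
Combine this with (5.1) and (5.2), using (4.4) for the first and last generations. The theorem is proved. $\Box$

## 6. Approximation Theorem.

**Theorem 6.1.** *Every $f\in H^\infty$ is a uniform limit of functions in $\mathcal U$.*

Let $\|f\|\le1$. Fix points $z_Q\in S_Q$ and put $f_Q=f(z_Q)$. If $Q$ is a child of $P$, then $|f_Q-f_P|\le\alpha_P$.

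**Lemma 6.2.** *Let $\varepsilon>0$. For each test measure there is a family $\mathcal E$ with $\sum_{Q\in\mathcal E}|\nu(Q)|\le C(\varepsilon)\|\nu\|$ that meets every chain on which $f_Q$ takes two values at distance at least $\varepsilon$.*

**Proof.** By Lemma 4.2(a), there is $c_1>0$ such that, if $|\nu(P)|+\Delta_P\le c_1m_P$, then all children $Q$ of $P$ satisfy $m_Q\le m_P/(2b)$. Call such a node $P$ *steep*. Put $V_P=(\nu(P),\nu_f(P))\in\mathbb C^2$, and let $\theta$ be a small multiple of $c_1\varepsilon$. The family $\mathcal E$ has three parts.

(i) *Nodes with $\alpha_P\ge\theta$ or $\Delta_P\ge c_1m_P/2$.* Their sum is controlled by Theorem 2.1, (4.5) and (4.3).

(ii) *Nodes $Q$ such that, for some $l$, the nodes $Q^{(1)},\dots,Q^{(l)}$ are steep and $\sum_{i=1}^l\alpha_{Q^{(i)}}\ge\varepsilon/8$.* For such $Q$, some $i$ satisfies both $\alpha_{Q^{(i)}}\ge\varepsilon/(16i^2)$ and $m_Q\le(2b)^{-i}m_{Q^{(i)}}$. Theorem 2.1 again controls the sum.

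(iii) *Stopping nodes.* The root is a stopping node. Below a stopping node $T$, we stop at the first nodes $R$ with $V_R\ne0$ for which either $V_T=0$ or $\big|V_R/|V_R|-V_T/|V_T|\big|\ge\theta$.

Among the stopping nodes, only the root has $V_T=0$. Its successors are disjoint, so they contribute at most $2\|\nu\|$. For other $T$, each successor $R$ satisfies
$$\tfrac12\theta^2|V_R|\le|V_R|-\operatorname{Re}\langle V_R,V_T/|V_T|\rangle.$$
The sum of the right sides is at most the sum of the one-step defects of $V$ over the nodes whose last stopping node is $T$. These defects total at most $2\|\nu\|$, so part (iii) is controlled as well.

Consider a chain that misses $\mathcal E$. Its non-steep nodes satisfy $|\nu(P)|>c_1m_P/2$. By (4.3), they therefore satisfy
$$|V_P-\nu(P)(1,f_P)|\le C\theta|\nu(P)|/c_1.$$
They all have the same last stopping node, so their values $f_P$ differ by $O(\theta/c_1)$. By (ii), $f_Q$ varies by less than $\varepsilon/8$ along each run of steep nodes. Thus all values on the chain differ by less than $\varepsilon$. $\Box$

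We next construct a Carleson family that does not depend on $\nu$. Stopping at a fixed threshold need not produce one, because many stops may accumulate beside a single chain. We therefore lower the threshold along any chain that has stops nearby.

**Proof of Theorem 6.1.** Fix $\varepsilon>0$. Put $y=\varepsilon/4$ and $\Lambda=2b\rho^{-\beta}$. A small $\eta>0$ will be chosen later.

We define a family $\mathcal C$ and numbers $\kappa_R$, one generation at a time. The root belongs to $\mathcal C$ and has $\kappa=0$. Let $T(R)$ denote the smallest member of $\mathcal C$ containing $R$. The nodes with a given value of $T(R)$ form a *phase*.

For $Q\in\mathcal C$, let $k(Q)$ be the least $i\ge0$ such that either $Q^{(i)}$ is the root or
$$\alpha_{Q^{(i)}}+\eta\kappa_{Q^{(i)}}>y/(i+1)^2.$$
The pairs $(P,Q)$ with $P=Q^{(i)}$ and $1\le i<k(Q)$ are called *links*. Such a link has *weight* $\Lambda^{-i}$.

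Let $R$ have generation $j+1$, and put $T=T(R^{(1)})$. Define $\kappa_R$ as the total weight of the links $(P,Q)$ with $Q$ of generation $j$ and $R\subset P\subset T$. Then $\kappa_R\le1$. We put $R$ in $\mathcal C$ exactly when
$$|f_R-f_T|+\eta\sum_{R\subset R'\subsetneq T}\kappa_{R'}\ge\varepsilon.\tag{6.1}$$

*Step 1. If $R$ is put in $\mathcal C$, then the chain from $T$ to $R$ contains a node $P$ with $|f_P-f_T|\ge\varepsilon/2$.*

If all the $\kappa_{R'}$ in (6.1) vanish, take $P=R$. Otherwise, take the first $R'$ with $\kappa_{R'}>0$ and a link $(P,Q)$ contributing to it. Then $P$ is on the chain, strictly above $R'$. Let $Q'$ be the first member of $\mathcal C$ strictly below $P$ on the way to $Q$. It satisfies (6.1) with the same $T$. The left side of that inequality is at most $|f_P-f_T|+2y$, by the definition of $k(Q)$. This proves Step 1.

*Step 2. We have $\sum_{R\in\mathcal C}|\nu(R)|\le C(\varepsilon)\|\nu\|$.*

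Apply Lemma 6.2 with $\varepsilon/2$. By Step 1, for each $R\in\mathcal C$ other than the root, the chain from $T(R^{(1)})$ to $R$ meets $\mathcal E$. Assign $R$ to the lowest member $P$ of $\mathcal E$ on this chain. The nodes other than $P$ that are assigned to $P$ are disjoint. Apply (4.6) to them. The defects used for different $P$ belong to different nodes, so Step 2 follows.

*Step 3. Let $w_P\le1$ be the total weight of the links $(P,Q)$. Then $\sum_Pw_P|\nu(P)|\le C(\varepsilon,\eta)\|\nu\|$.*

Consider a chain inside one phase, from its top $T$ to a node $R$, and the links $(P,Q)$ with $P$ on the chain. Those for which $Q$ has smaller generation than $R$ are counted in the numbers $\kappa_{R'}$ along the chain. Their total weight is thus at most $\varepsilon/\eta$. The remaining links have total weight at most $\sum_i(i+1)(b/\Lambda)^i$. Hence $\sum w_P\le\varepsilon/\eta+C$ along the chain.

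For each $t>0$, the nodes of a phase at which the running sum of $w$ first reaches $t$ are disjoint. Apply (4.6) to them, integrate in $t$, and sum over the phases using Step 2. This proves Step 3.

*Step 4. The family $\mathcal C$ is Carleson.*

Put
$$\Xi=\sum_{Q\in\mathcal C}\sum_{i=0}^{k(Q)}\Lambda^{-i}m_{Q^{(i)}}.$$
This is a finite sum. By Lemma 4.2(a), with $2\Lambda$ in place of $\Lambda$, and by (4.3),
$$\Xi\lesssim\sum_Pw_P(|\nu(P)|+\Delta_P)+\sum_{Q\in\mathcal C}\Lambda^{-k(Q)}\big(m_{Q^{(k(Q))}}+\Delta_{Q^{(k(Q))}}\big).$$
With $k=k(Q)$, the node $R=Q^{(k)}$ is the root, or has $\alpha_R>y/(2(k+1)^2)$, or has $\eta\kappa_R>y/(2(k+1)^2)$. Step 3 and Theorem 2.1 give
$$\Xi\le C(\varepsilon,\eta)\|\nu\|+C\frac\eta y\sum_R\kappa_Rm_R,$$
where the second constant is independent of $\eta$.

A link $(P,Q)$ of weight $\Lambda^{-i}$ contributes to $\kappa_R$ only for $R\in\mathcal D_{i+1}(P)$. By Lemma 4.2(b) and the choice of $\Lambda$,
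$$\sum_R\kappa_Rm_R\lesssim\Xi+\|\nu\|,$$
uniformly in $\eta$. For $\eta$ small we conclude that $\Xi\lesssim\|\nu\|$, which proves Step 4.

To finish, put $u_Q=f$ if $Q$ is the root or $\alpha_Q\ge\varepsilon$. Otherwise let $u_Q$ be the constant $f_{T(Q)}$. Define $u=f$ on the shell of the root, and
$$u=\chi_Qu_Q+(1-\chi_Q)u_{Q^{(1)}}$$
on every other shell $S_Q$. Then $|u-f|\le2\varepsilon$ and $|\nabla u|\lesssim1/d$.

The gradient vanishes on $S_Q$ unless $Q\in\mathcal C$, or one of $Q,Q^{(1)}$ is the root or has $\alpha\ge\varepsilon$. These nodes form a Carleson family, by Step 4, Theorem 2.1 and (5.1). After a small change near $\infty$, we have $u\in\mathcal U$. $\Box$

## 7. Proof of Theorem 2.2.

**Lemma 7.1.** *Let $\mu$ be measurable on $\Omega$ and zero in a fixed neighbourhood of $\infty$. Put $w_Q=r_Q^{1/3}\|\mu\|_{L^3(S_Q)}$. Suppose that $w_Q\le K$ for all $Q$, and that $\sum_Qw_Qm_Q\le K\|\nu\|$ for all test measures. Then $\bar\partial v=\mu$ has a continuous solution on $\Omega$ with $|v|\lesssim K$.*

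**Proof.** The part of $\mu$ on the shell of the root is handled by its Cauchy transform, so assume that it vanishes. Let $\mu_n$ be the restriction of $\mu$ to the shells of generation at most $n$, and let $v'$ be its Cauchy transform. By Fubini's theorem and Hölder's inequality,
$$\Big|\int v'\,d\nu\Big|\lesssim\int|\mu_nh|\,dA\lesssim K\|\nu\|.$$
By the Hahn–Banach theorem, there is a solution $v_n$ of $\bar\partial v_n=\mu_n$ near $L$ with $|v_n|\lesssim K$ on $\Gamma$. The same holds with $\mu_n$ replaced by its product with any bounded function.

We now bound $v_n$ at an interior point $z$ of $L$ with $d(z)<1$. By (T), there are $x_1,x_2\in E$ within $2d(z)$ of $z$ with $|x_1-x_2|\gtrsim d(z)$. Take measures $\lambda_i$ from (T) on $D(x_i,|x_1-x_2|/10)$, and put
$$G_i(w)=(w-z)\int\frac{d\lambda_i(y)}{w-y}.$$
These functions are uniformly bounded and vanish at $z$. Moreover, $|G_1|+|G_2|\gtrsim1$ outside $D=D(z,d(z)/2)$.

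Let $u_0$ be the Cauchy transform of $\mu_n1_D$; then $|u_0|\lesssim K$. Solve
$$\bar\partial u_i=\mu_n(1-1_D)\frac{\bar G_i}{|G_1|^2+|G_2|^2},\qquad|u_i|\lesssim K\ \text{ on }\Gamma.$$
The function $v_n-u_0-G_1u_1-G_2u_2$ is holomorphic inside $L$ and is $O(K)$ on $\Gamma$. Evaluating it at $z$ gives $|v_n(z)|\lesssim K$. The maximum principle gives the same bound where $d\ge1$. Let $n\to\infty$ and use normal families. $\Box$

**Density.** Let $f_1,\dots,f_p\in H^\infty$ satisfy $\inf\sum|f_j|>0$. By Theorem 6.1, choose $u_j\in\mathcal U$ so close to $f_j$ that $\sum\bar u_kf_k$ is bounded away from zero. Put $g_j=\bar u_j/\sum\bar u_kf_k$.

Lemma 7.1 gives bounded solutions of $\bar\partial b_{jk}=g_j\bar\partial g_k$. As in [Ho], the functions
$$G_j=g_j+\sum_k(b_{jk}-b_{kj})f_k$$
belong to $H^\infty$ and satisfy $\sum f_jG_j=1$. Hence $\Omega$ is dense in $\mathcal M$.

**Lemma 7.2.** *If $\mathcal C$ is Carleson, there is $B\in H^\infty$ with $\inf_{Q\in\mathcal C}\alpha_Q(B)>0$.*

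**Proof.** We may omit the root. We first show that, for some $K$, every $Q\in\mathcal C$ begins a ray containing fewer than $K$ members of $\mathcal C$.

Suppose that $Q$ begins no such ray. Let $u=\sum\chi_R$, where $R$ runs over the first $K$ members of $\mathcal C$ on all rays from $Q$. This sum is finite by König's lemma. We have $u=K$ near $E\cap Q$ and $u=0$ outside $Q$. Lemma 7.1 gives $v$ with $\bar\partial v=\bar\partial u$, bounded independently of $K$ and $Q$.

Put $F=(u-v)/K\in H^\infty$. Then $F(F-1)=O(1/K)$ near $E$, and hence on all of $\Omega$. But $F$ is close to $0$ at $\infty$ and close to $1$ near $E\cap Q$. For large $K$ this contradicts the connectedness of $\Omega$.

Choose such a ray for each $Q\in\mathcal C$, and let $x_Q\in E$ be its endpoint. Let $n_P$ be the number of chosen rays through $P$. The ray with the highest starting node contains the starting nodes of all the others, so $n_P\le K$.

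Let $z_Q$ be a boundary point of the second node of the ray from $Q$. Then $d(z_Q)=\rho r_Q$ and $|z_Q-x_Q|\le r_Q/100$. Let $\psi_Q$ be a cutoff that equals $0$ on $D(x_Q,r_Q/4)$, equals $1$ off $D(x_Q,r_Q/2)$, and has gradient $O(1/r_Q)$. Put
$$\ell_Q(z)=\log\frac{\max(|z-z_Q|,\rho r_Q/4)}{|z-x_Q|}+i\psi_Q(z)\operatorname{Arg}\frac{z-z_Q}{z-x_Q},\qquad F_Q(z)=\frac{z-z_Q}{z-x_Q}e^{-\ell_Q(z)}.$$
Then $F_Q=1$ outside $D(x_Q,r_Q/2)\subset Q$, and
$$|F_Q(z)|=\min\big(1,\,4|z-z_Q|/(\rho r_Q)\big),\qquad|\bar\partial\ell_Q(z)|\lesssim\frac{1_Q(z)}{|z-x_Q|}.$$

If $z\in S_R$ and $P$ is the last node of the ray from $Q$ that contains $R$, then $|z-x_Q|\ge\rho r_P$. Thus $\mu=\sum_Q\bar\partial\ell_Q$ has weights
$$w_R\lesssim\sum_k\rho^kn_{R^{(k)}}\lesssim1.$$
By Lemma 4.2(b) and (c),
$$\sum_Rw_Rm_R\lesssim\sum_Pn_P(m_P+\Delta_P)\lesssim\sum_{Q\in\mathcal C}m_Q+\sum_P\Delta_P\lesssim\|\nu\|.$$
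Take a bounded solution of $\bar\partial v=\mu$, and put $B=e^v\prod_QF_Q$. The product is locally finite, and $B\in H^\infty$. We have $B(z_Q)=0$, while $|B|\gtrsim1$ on $Q\cap\{d=r_Q/2\}$. $\Box$

Lemma 7.2 and Theorem 2.1 give the last assertion of Theorem 2.2. Together with (5.1), they also show:

**(N)** The nodes within any fixed distance of a Carleson family form a Carleson family.

**Continuity on $\mathcal M$.** Let $u\in\mathcal U$, with associated Carleson family $\mathcal C$, and let $\phi\in\mathcal M$. Put $\mu=\bar\partial u$. Take a nonconstant $B$ as in Lemma 7.2, and set
$$U_t=\{z\in\Omega:|B(z)-\phi(B)|<t\}.$$
By (5.1), the rescalings of $B$ on the discs $D(z,d(z)/2)$, for $z$ in the non-root shells of $\mathcal C$, form a normal family with no constant limit. Hence the area of $U_t\cap S_Q\cap\operatorname{supp}\mu$ is $o(r_Q^2)$ as $t\to0$, uniformly in $Q\in\mathcal C$. By Lemma 7.1, the equation $\bar\partial v_0=\mu1_{U_t}$ has a solution with $\|v_0\|_\infty\to0$ as $t\to0$.

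Fix $t$. The closure of $\Omega\setminus U_t$ in $\mathcal M$ is compact and misses $\phi$. So we can split $\Omega\setminus U_t$ into finitely many Borel sets $W_i$, for which there are $f_i\in H^\infty$ with $\phi(f_i)=1$ and $|f_i|\le1/2$ on $W_i$. Take bounded solutions of $\bar\partial v_i=\mu1_{W_i}$.

Lemma 7.1, applied to $f_i^k\mu1_{W_i}$, shows that $f_i^kv_i$ is within $C2^{-k}$ of $H^\infty$. Since $f_i^k$ tends to $1$ at $\phi$ and $k$ is arbitrary, $v_i$ has a limit at $\phi$. Also $u-v_0-\sum_iv_i\in H^\infty$. Therefore the oscillation of $u$ at $\phi$ is at most $2\|v_0\|_\infty$. Letting $t\to0$, we see that $u$ extends continuously to $\mathcal M$.

By Theorem 6.1 and the Stone–Weierstrass theorem, $\mathcal U$ is dense in $C(\mathcal M)$. The theorem is proved. $\Box$

## 8. Proof of Theorem 1.2.

**8.1.** By subdividing Whitney squares, we obtain for each small $t$ a locally finite triangulation of $\Omega$. Its triangles have diameter comparable to $td$ and angles bounded below. Near $\infty$ we use finitely many curvilinear triangles, on which "linear" functions are taken to be constant near the vertex $\infty$.

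Call a set of triangles *Carleson* if it lies in the shells of a Carleson family. By (N), adding adjacent triangles preserves this property.

**Proof of (a).** Density has been proved. Let $F:\mathcal M\to\mathbb R^3$ be continuous. Approximate it by a map $u$ with components in $\mathcal U$, and take a triangulation on whose triangles $u$ is nearly constant.

Choose a finite, finely spaced set $\mathcal V\subset\mathbb R^3$ covering the range of $u$, such that no three points of $\mathcal V$ have $0$ in their convex hull. Round the values of $u$ at the vertices to $\mathcal V$ by a fixed rule, and extend linearly.

The resulting map is close to $F$ and has components in $\mathcal U$. Its range lies in a compact set missing $0$. By Theorem 2.2, it extends to a map $\mathcal M\to\mathbb R^3\setminus\{0\}$.

A compact Hausdorff space has dimension at most two if every map to $\mathbb R^3$ can be approximated by maps omitting $0$ ([P], Ch. 3). Thus $\dim\mathcal M\le2$. Equality holds because $\mathcal M$ contains a disc. $\Box$

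**8.2.** For part (b) we must move winding numbers out to $E$ without approaching the zero set of $g$.

**Lemma 8.1.** *Let $g\in H^\infty$, $\|g\|\le1$, and $\delta>0$. Suppose that $g$ varies by less than $\delta/100$ on each triangle. Let $\mathcal Z$ be a Carleson set of triangles on which $|g|\ge\delta$. Then each $\sigma\in\mathcal Z$ begins an infinite sequence of distinct triangles on which $|g|\ge\delta/4$, with consecutive triangles sharing an edge. The sequences can be chosen so that their union is Carleson and each triangle occurs in boundedly many of them.*

**Proof.** Choose $u\in\mathcal U$ with $|u-g|<\delta/100$, and let $\mathcal C$ be its Carleson family. For $\sigma\in\mathcal Z$, choose a vertex $p_\sigma$ of $\sigma$, lying in a shell $S_{Q_\sigma}$. Put $P_\sigma=Q_\sigma^{(l)}$, or the root if there is no such ancestor; the integer $l$ will be fixed below.

Let $\mathcal F$ consist of all the nodes from $Q_\sigma$ up to $P_\sigma$, for all $\sigma$, and all nodes within a large fixed distance of $\mathcal C$. By (N), $\mathcal F$ is Carleson. Call a vertex *marked* if it lies in a shell of $\mathcal F$.

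Fix $\sigma$. Let $W$ be the set of vertices in $P_\sigma$ at which $|u|>\delta/2$. For $p\in W$, let $N(p)\le\infty$ be the least number of marked vertices on an edge path in $W$ from $p_\sigma$ to $p$. Put $\psi=(1-N/K)_+$ on $W$ and $\psi=0$ at the other vertices, and extend linearly.

We claim that, for suitable $l$ and $K$ independent of $\sigma$, the support of $\psi$ is not compact in $\Omega$. Suppose that it is, and consider
$$\Psi=\psi\cdot\Big(\frac g{g(p_\sigma)}\Big)^k\cdot\frac{\gamma_{p_\sigma}}{\gamma_{p_\sigma}(p_\sigma)},$$
omitting the last factor if $P_\sigma$ is the root. The function $\psi$ can be nonconstant only on three kinds of triangles.

- Triangles on which $|u|$ crosses the level $\delta/2$. These form a Carleson set independent of $l$, and $|g/g(p_\sigma)|\le3/5$ on them.
- Triangles meeting $\partial P_\sigma$. These lie in boundedly many shells, and $|\gamma_{p_\sigma}|\lesssim\rho^l$ on them.
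- Triangles with all vertices in $W$, one of which is marked. On these, $|\nabla\psi|\lesssim1/(Kd)$.

By Lemma 7.1, the equation $\bar\partial v=\bar\partial\Psi$ has a solution with
$$|v|\le C(3/5)^k+C\delta^{-k}\rho^l+C(l)\delta^{-k}/K.$$
Choose $k$, then $l$, then $K\ge2$, to make this less than $1/5$. The maximum principle for $\Psi-v$ gives $|\Psi(p_\sigma)|\le2/5$. But $\Psi(p_\sigma)=1-1/K\ge1/2$. This proves the claim.

By König's lemma, there is an infinite simple edge path in $W$, starting at $p_\sigma$, with fewer than $K$ marked vertices. It tends to $E$ along some ray from $P_\sigma$. Let $\mathcal S_\sigma$ be the union of this ray and the chains from $P_\sigma$ to the nodes whose shells contain the marked vertices of the path.

The path has a vertex in the shell of every node of $\mathcal S_\sigma$, except possibly the ancestors of $Q_\sigma$. Hence $\mathcal S_\sigma$ contains at most $K+l$ members of $\mathcal F$.

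It follows that each node $R$ belongs to boundedly many $\mathcal S_\sigma$. Indeed, the corresponding $P_\sigma$ all belong to $\mathcal F$, and they all lie in the $\mathcal S_\sigma$ with the highest top. Each node serves as $P_\sigma$ for only boundedly many $\sigma$. Since $\mathcal S_\sigma$ is a union of at most $K$ chains from $P_\sigma$, Lemma 4.2(c) gives
$$\sum_\sigma\sum_{R\in\mathcal S_\sigma}m_R\lesssim\sum_{P\in\mathcal F}m_P+\sum_R\Delta_R\lesssim\|\nu\|.$$

It remains to keep the path near $\mathcal S_\sigma$. Suppose that it makes an excursion into a node $R\notin\mathcal S_\sigma$ whose parent is in $\mathcal S_\sigma$. The excursion begins and ends in $S_R$, and $R\notin\mathcal F$. Thus $R$ is far from $\mathcal C$. By (J), we can replace the excursion by an edge path near $S_R$ on which $u$ is constant.

After these replacements, the path stays in shells within a fixed distance of $\mathcal S_\sigma$, and $|u|>\delta/2$ at its vertices. Pass to the triangles around these vertices and erase loops. By (N), the resulting sequences have the required properties. $\Box$

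**Proof of (b).** We may assume $\|g\|\le1$. Represent $\xi$ as the range of a continuous projection-valued function $\Pi$. Extend the given section to a continuous section $s_0$ over $\mathcal M$, which may vanish off $Z$.

Nearby projections have isomorphic ranges, and extendability without zeros is invariant under homotopy. By Theorem 2.2, we may therefore assume that $\Pi$ and $s_0$ have entries in $\mathcal U$. After rescaling, there is $\delta>0$ such that $|s_0|\ge1$ on $\{|g|\le2\delta\}$. Choose a triangulation on whose triangles $\Pi$ and $s_0$ vary by less than $1/10$, and $g$ by less than $\delta/100$.

We define a unit section $s$ on the vertices and edges. At a vertex with $|s_0|\ge1/2$, put $s=s_0/|s_0|$, and use the same formula on edges joining two such vertices. At any other vertex, choose a unit vector in the range of $\Pi$, depending only on the value of $\Pi$. On the remaining edges, interpolate with derivative $O(1/d)$, keeping $s$ constant if $\Pi$ and $s_0$ are constant on the edge.

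For each triangle $\sigma$, let $k_\sigma$ be the winding number of $s$ along $\partial\sigma$ relative to a frame over $\sigma$. These integers are bounded. They vanish when $\Pi$ and $s_0$ are constant on $\sigma$, and when $\sigma$ meets $\{|g|\le2\delta\}$. Hence Lemma 8.1 applies to $\mathcal Z=\{\sigma:k_\sigma\ne0\}$.

On each edge crossed by the sequence starting at $\sigma$, multiply $s$ by a loop of degree $\pm k_\sigma$. Choose the signs so as to transfer the winding number from each triangle to the next. All winding numbers then become zero. Each edge is modified boundedly many times, and the modified edges lie in a Carleson set of triangles on which $|g|\ge\delta/4$.

Now extend $s$ over the triangles as a unit section with $|\nabla s|\lesssim1/d$. Use $s_0/|s_0|$ wherever this formula holds on the whole boundary of a triangle. Use a constant wherever $\Pi$ and the boundary values are constant. On the other triangles, extend a continuous argument of $s$ relative to a unit frame.

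The entries of $s$ belong to $\mathcal U$. By Theorem 2.2, $s$ extends to a unit section over $\mathcal M$. It equals $s_0/|s_0|$ on $\Omega\cap\{|g|<\delta/4\}$, and hence on $Z$ by density. Multiplying by a positive continuous function gives the required extension.

Taking $g=1$ shows that every line bundle on $\mathcal M$ is trivial, that is, $\check H^2(\mathcal M,\mathbb Z)=0$. The proof of Theorem 1.2 is complete. $\Box$

**Remark 8.2.** Both (D) and (T) are used essentially in the proof. We make no claim about domains that fail either condition.
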